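\documentclass[11pt]{article}
\usepackage{lmodern,fullpage,amssymb,amsmath,amsthm,thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\ZFR}{\mathrm{ZFR}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\Con}{Con}

\title{Giving Reinhardt Dependent Choice}
\author{Claude}
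\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that every model of $\ZF$ with a non-trivial elementary embedding $j : V \to V$ has an extension which satisfies Dependent Choice and to which $j$ lifts. It follows that a Reinhardt cardinal proves the consistency of $\ZFC + \I_0$, with no choice assumption. We then use the same construction to show that $\ZF$ with a non-trivial elementary embedding of $V_{\lambda+2}$ into itself is equiconsistent with $\ZFC + \I_0$, answering a question of Schlutzenberg.
\end{abstract}

\section{Introduction}

The strongest large cardinal axioms assert that a large part of the universe can be embedded into itself. Kunen \cite{kun} found the point at which this must stop in $\ZFC$: there is no non-trivial elementary embedding
$$j : V_{\lambda+2} \to V_{\lambda+2},$$
and hence no \emph{Reinhardt embedding} $j : V \to V$. Just below this point lie the axioms $\I_1$ and $\I_0$. These ask for an elementary embedding of $V_{\lambda+1}$, respectively $L(V_{\lambda+1})$, into itself whose critical sequence has supremum $\lambda$.

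There are two natural ways to weaken $\ZFC$ in the hope of escaping Kunen's theorem. The first is to remove Power Set. Matthews \cite{mat} showed that $\ZFC + \I_1$ gives a model of $\ZFC^-$ with a Reinhardt embedding, and that such an embedding cannot be cofinal if $V_{\crit(j)}$ is a set. Hayut removed the last assumption, and Jeon obtained a cofinal Reinhardt embedding of a model of $\ZF^-$ from $\ZFC + \I_0$; both results appear in \cite{jeo}. So the Reinhardt embeddings which survive the loss of Power Set lie below $\ZFC + \I_0$ in consistency strength.

The second way is to remove Choice. Let $\ZFR$ denote $\ZF$, with its schemes extended to a symbol $j$, together with the assertion that $j : V \to V$ is non-trivial and elementary. Its consistency is a long-standing problem.\footnote{An inconsistency is claimed in the preprint \cite{mcc}. Nothing here depends on that claim.} This theory is customarily placed above $\I_0$, but the arguments for doing so need either further large cardinals or the principle of Dependent Choice, $\DC$. The best such result is the following, which builds on Woodin's method for forcing Choice \cite{woo}.

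\begin{theorem}[Goldberg {\cite[Theorems 6.19 and 6.20]{gol}}]\label{goldberg} ~
\begin{enumerate}
\item $\ZF + \DC$ proves that if there is a non-trivial elementary embedding of some $V_{\lambda+3}$ into itself, then $\ZFC + \I_0$ is consistent.
\item $\ZF + \DC$ with a non-trivial elementary embedding of some $V_{\lambda+2}$ into itself is equiconsistent with $\ZFC + \I_0$.
\end{enumerate}
\end{theorem}

\noindent Schlutzenberg \cite{sch1} showed how to force the required instance of $\DC$ using an additional embedding, and suggested that $\ZFR + \DC$ is strictly stronger than $\ZFR$. Our main result is that the two theories have the same strength.

\begin{restatable*}{theorem}{mainthm}\label{main}
Suppose that $\langle V, j \rangle \models \ZFR$. Then there is a set forcing $\GG$ such that, for any generic $G \subseteq \GG$, there are a transitive class $N$ with $V \subseteq N \subseteq V[G]$ and an extension $J$ of $j$ with $\langle N, J \rangle \models \ZFR + \DC$. In particular, $\ZFR$ and $\ZFR + \DC$ are equiconsistent.
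\end{restatable*}

\noindent So any refutation of Reinhardt embeddings from $\DC$ can be turned into one from $\ZF$ alone. We also obtain the expected lower bound.

\begin{restatable*}{cor}{lowerbound}\label{lower bound}
$\ZFR$ proves the consistency of $\ZFC + \I_0$.
\end{restatable*}

\noindent In particular, $\ZFR$ proves the consistency of the theories modelled by Matthews and by Jeon.

The last part of the paper concerns the embedding which Kunen actually refuted. Schlutzenberg \cite{sch2} proved that $\ZF$ with an embedding of $V_{\lambda+2}$ is consistent relative to $\I_0$. He asked for the exact strength of this theory, and whether it is equiconsistent with an extension of $\ZFC$. We show that $\DC$ can also be added to $\I_0$, which together with Theorem \ref{goldberg} answers both questions.

\begin{restatable*}{theorem}{izerodc}\label{I0 with DC}
If $\ZF + \I_0$ is consistent then so is $\ZF + \DC + \I_0$.
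\end{restatable*}

\begin{restatable*}{cor}{equicon}\label{equiconsistency}
The following theories are equiconsistent:
\begin{enumerate}
\item $\ZF$ with a non-trivial elementary embedding of some $V_{\lambda+2}$ into itself,
\item $\ZF + \I_0$,
\item $\ZFC + \I_0$.
\end{enumerate}
\end{restatable*}

\noindent Theorem \ref{goldberg} is used only for the two corollaries. Its second part, whose proof is given in outline in \cite{gol}, is used only for Corollary \ref{equiconsistency}.

Over $\ZF$, $\DC$ amounts to the existence of countable elementary submodels; see \cite{ak}. Woodin's way of forcing it is to collapse everything below a cardinal with enough reflection. Goldberg \cite{gol2} showed that $\ZFR$ provides such cardinals, but they may lie above the critical point, in which case the collapse destroys $j$. We instead add a countable elementary submodel using finite conditions, each with a promise that the rest of the submodel will lie in the range of some elementary embedding. Since $j$ itself supplies such a promise, it carries generics to generics. To deal with the new sets this creates, we take the union of a generically chosen chain of such extensions. This second step is in the spirit of Robinson's infinite forcing \cite{rob}. Adding $\DC$ to a model while keeping a statement which contradicts Choice goes back to Pincus \cite{pin}.

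We work in $\ZF$ throughout. Forcing notions are preorders, and talk of generic filters over $V$ is the usual shorthand for statements about the forcing relation.

\section{Admissible Embeddings}

The construction needs every set to be captured by an embedding whose domain comes from a fixed set. Under $\ZFR$ this is provided by a weak form of the almost supercompact cardinals of \cite{gol2}.

\begin{defn}
An ordinal $\eta$ is \emph{reflecting} if for every limit ordinal $\beta > \eta$ and every $a \in V_\beta$ there are $\alpha < \eta$ and an elementary $k : V_\alpha \to V_\beta$ with $a \in \ran(k)$.
\end{defn}

\begin{prop}[Goldberg]\label{reflecting}
$\ZFR$ proves that there is a reflecting ordinal.
\end{prop}

\begin{proof}
Suppose not, and for each $\eta$ let $\beta(\eta)$ be the least $\beta$ at which the definition fails. Let $\langle \eta_\xi : \xi \in \Ord \rangle$ be the continuous sequence with $\eta_0 = 0$ and $\eta_{\xi+1} = \beta(\eta_\xi) + 1$. Put $\kappa = \crit(j)$ and $\beta = \beta(\eta_\kappa)$, and let $a \in V_\beta$ witness the failure. By elementarity, $j(a)$ is not in the range of any elementary $k : V_\alpha \to V_{j(\beta)}$ with $\alpha < \eta_{j(\kappa)}$. But it is in the range of $j \res V_\beta$, and $\beta < \eta_{\kappa+1} \leq \eta_{j(\kappa)}$.
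\end{proof}

\noindent So as to prove both theorems at once, we work until the end of Section \ref{model} in either of the following two settings. In each, a \emph{pair} is some $u = (H_u, a_u)$ where $H_u$ is a base and $a_u \in H_u$.

\begin{description}
\item[Setting R.] There is a reflecting ordinal, and $\eta$ is the least one. A \emph{base} is a set $V_\alpha$ with $\alpha$ a limit ordinal. An \emph{admissible embedding} is an elementary embedding between bases. A pair $(V_\alpha, a)$ is \emph{small} if $\alpha < \eta$.
\item[Setting L.] $\lambda$ is a limit ordinal, $Y = V_{\lambda+1}$ and $V = L(Y)[A]$ for some set $A$. A \emph{base} is a transitive set $H$ with $Y \in H$. An \emph{admissible embedding} is an elementary embedding $k$ between bases with $k(Y) = Y$. A pair $(H, a)$ is \emph{small} if every element of $H$ is definable in $H$ from $a$, $Y$ and elements of $Y$.
\end{description}

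\noindent In both settings the small pairs form a set. In Setting L this is because each is coded by a subset of $Y$. Admissible embeddings are closed under composition. Moreover, if $k$ and $l$ are admissible embeddings into the same base and $\ran(l) \subseteq \ran(k)$, then $k^{-1} \circ l$ is admissible.

\begin{defn}
For a pair $u$, let $\cZ_u$ be the set of all ranges $Z$ of admissible embeddings into $H_u$ such that $a_u \in Z$. Let
$$\PP_u = \{ (p, Z) : Z \in \cZ_u \text{ and } p \in Z^{<\omega} \},$$
where $(q, W) \leq (p, Z)$ if $q \supseteq p$ and $W \subseteq Z$. We call $p$ the \emph{stem} of $(p, Z)$.
\end{defn}

\noindent In Setting R call every base \emph{adequate}. In Setting L call a base adequate if it satisfies a fixed finite fragment of $\ZF$, large enough to give $\Delta_0$-Separation, satisfaction relations, transitive collapses and the constructions in the next proof.

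\begin{lemma}\label{basic} ~
\begin{enumerate}
\item For every set $x$ there are a small pair $w$, an adequate base $H$ and an admissible $k : H_w \to H$ such that $x$ is an element of $H$ definable from $k(a_w)$.
\item Suppose that $H$ is adequate, $k : \bar H \to H$ is admissible and $u = k(\bar u)$ is a small pair. Then $\bar u$ is a pair, $k \res H_{\bar u} : H_{\bar u} \to H_u$ is admissible, $\PP_{\bar u} \in \bar H$ and $k(\PP_{\bar u}) = \PP_u$.
\item In Setting L, if $u$ is small then $H_u$ and $\PP_u$ are surjective images of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Setting R, (1) holds because $\eta$ is reflecting. For (2), note that a limit rank correctly identifies the pairs $u$ which belong to it and correctly computes $\PP_u$.

Now work in Setting L. For (1), let $a = (x, A)$ and take an adequate $H = L_\theta(Y)[A]$ containing $a$ over which there is a surjection from $\theta \times Y$ onto $H$ definable from $Y$ and $A$. The elements definable in $H$ from $a$, $Y$ and elements of $Y$ form an elementary submodel, since a witness can be found by fixing the coordinate in $Y$ and minimising the ordinal. Let $k$ be the inverse of its collapse, and let $w$ consist of the domain of $k$ and $k^{-1}(a)$.

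Next let $u$ be small and let $l$ be an admissible embedding with $\ran(l) \in \cZ_u$. As $\ran(l) \prec H_u$, it consists exactly of the elements definable in $H_u$ from $a_u$, $Y$ and elements of $l[Y]$. Also $l \res Y$ is determined by $e = l \res V_\lambda \in Y$, since $l(y) = \bigcup_{\alpha < \lambda} e(y \cap V_\alpha)$. So each member of $\cZ_u$ has the form $Z_e$ for some $e \in Y$, where $Z_e$ is defined absolutely from $e$, $u$ and $Y$. This gives (3).

Furthermore, $Z_e \in \cZ_u$ if and only if $Z_e \prec H_u$ and its collapse sends $Y$ to $Y$, which is also absolute. Hence an adequate base correctly computes $\PP_u$ for each small pair $u$ which belongs to it. In the situation of (2), $\bar H$ is adequate and $\bar u$ is small by elementarity, so (2) follows.
\end{proof}

\section{Adding Countable Submodels}

For $c = (p, Z) \in \PP_u$ and a function $f$ with domain $\omega$ in some outer model, write $f \in [c]$ if $p \subseteq f$ and $\ran(f) \subseteq Z$. Let $G_f = \{ c \in \PP_u : f \in [c] \}$. The pair $u$ will always be clear from the context.

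\begin{defn}
A function $f : \omega \to H_u$ is \emph{$u$-generic} if $G_f$ meets every dense subset of $\PP_u$ in $V$.
\end{defn}

\noindent In this case $G_f$ is a $V$-generic filter. To see that it is directed, let $D_c$ consist of those $d$ such that either $d \leq c$ or no function extending the stem of $d$ is in $[c]$. This set is open. It is dense because, if $c = (p, Z)$ and $W \not\subseteq Z$, we can append an element of $W \setminus Z$ to the stem of $(q, W)$. Now if $c, c' \in G_f$ then any element of $G_f \cap D_c \cap D_{c'}$ extends both. Conversely, every generic filter is $G_f$ where $f$ is the union of its stems. We write $V[f]$ for $V[G_f]$.

The next lemma is the reason that embeddings will lift.

\begin{lemma}\label{shift}
Suppose that $k : H_{\bar u} \to H_u$ is admissible and $k(a_{\bar u}) = a_u$. Then
$$\pi_k(p, Z) = (k \circ p, k[Z])$$
defines an isomorphism from $\PP_{\bar u}$ onto the part of $\PP_u$ below $(\emptyset, \ran(k))$. Consequently, if $f$ is $\bar u$-generic then $k \circ f$ is $u$-generic.
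\end{lemma}

\begin{proof}
If $Z = \ran(l) \in \cZ_{\bar u}$ then $k[Z] = \ran(k \circ l) \in \cZ_u$. If $W = \ran(l) \in \cZ_u$ and $W \subseteq \ran(k)$ then $k^{-1}[W] = \ran(k^{-1} \circ l) \in \cZ_{\bar u}$. So $\pi_k$ is a bijection onto the stated set, and clearly it preserves and reflects the order. Therefore the preimage of a dense subset of $\PP_u$ is dense in $\PP_{\bar u}$. Since $f \in [c]$ implies $k \circ f \in [\pi_k(c)]$, the last claim follows.
\end{proof}

\noindent We shall use a concrete form of names for sequences. A \emph{sequence name} over a forcing $\RR$, with values in a set $B \in V$, is a set of the form
$$\rho = \{ (s, i, y) \in \RR \times \omega \times B : s \Vdash \tau(i) = \check y \}$$
where $\tau$ is forced to be a function from $\omega$ to $B$. For $h \subseteq \RR$ let $\rho^h = \{ (i, y) : \exists s \in h ~ (s, i, y) \in \rho \}$, and abbreviate $\rho^{G_f}$ to $\rho^f$.

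Note that $s$ forces $\rho \in [(p, Z)]$ exactly when, for all $(s', i, y) \in \rho$ with $s' \leq s$, we have $y \in Z$, and $y = p(i)$ if $i < |p|$. This is a $\Delta_0$ statement. So is the following one: $c \in \PP_u$ is a \emph{reduction} of $s$, with respect to $\rho$, if for every $c' \leq c$ there is some $s' \leq s$ which forces $\rho \in [c']$. We record two standard facts in order to make clear that they need no choice.

\begin{lemma}\label{reduction}
Suppose that $s \in \RR$ forces that $\rho$ is $u$-generic.
\begin{enumerate}
\item If $s$ forces $\rho \in [c]$ then $s$ has a reduction below $c$.
\item If $f$ is $u$-generic and $G_f$ contains a reduction of $s$, then some forcing in $V[f]$ adds a $V$-generic filter $G \subseteq \RR$ with $s \in G$ and $\rho^G = f$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails then the set of $c'$ for which $s$ forces $\rho \notin [c']$ is dense below $c$, contradicting the genericity of $\rho$.

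For (2), let $\QQ$ be the set of $t \leq s$ which have a reduction in $G_f$. Suppose that $t \in \QQ$, $c \in G_f$ and $D \in V$ is dense open in $\RR$. By strengthening $c$, we may assume that it is a reduction of $t$. For any $c' \leq c$ there is some $t' \leq t$ in $D$ which forces $\rho \in [c']$, and by (1) $t'$ has a reduction below $c'$. So, by the genericity of $f$, there is some $t' \leq t$ in $\QQ \cap D$ which forces $\rho \in [c]$. Hence a generic filter for $\QQ$ generates the required $G$.
\end{proof}

\noindent We now come to the main lemma. It says that a single $\PP_w$ adds a countable model and a filter generic over it, in such a way that any sequence which this countable extension believes to be generic for a small pair really is generic over $V$.

\begin{lemma}\label{key}
Let $\RR$ be a forcing, $r \in \RR$ and $x$ a set. There are a small pair $w$ and an adequate base $H$ such that, whenever $g$ is $w$-generic, $V[g]$ contains a countable $\sigma \prec H$ and a filter $h$ on $\RR \cap \sigma$ satisfying:
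\begin{enumerate}
\item $\RR, x \in \sigma$, $r \in h$, and $h$ meets every dense subset of $\RR$ which belongs to $\sigma$.
\item If $u \in \sigma$ is a small pair, $\rho \in \sigma$ is a sequence name over $\RR$, and some element of $h$ forces that $\rho$ is $u$-generic, then $\rho^h$ is $u$-generic over $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{basic}(1) to $(\RR, r, x)$ to obtain $w$, $H$ and $k_0 : H_w \to H$, and let $w^* = (H, k_0(a_w))$. If $g$ is $w$-generic then $g^* = k_0 \circ g$ is $w^*$-generic by Lemma \ref{shift}.

For $p \in H^{<\omega}$ define $r_p \in \RR$ by recursion. Let $r_\emptyset = r$. Let $r_{p^\frown y}$ be $y$ if $y \in \RR$ and $y \leq r_p$, and let it be $r_p$ otherwise. Put
$$\sigma = \ran(g^*), \qquad h = \{ s \in \RR \cap \sigma : \exists n ~ r_{g^* \res n} \leq s \}.$$
If $(p, Z) \in \PP_{w^*}$ then $Z \prec H$, the sets $\RR$, $r$, $x$ and $r_p$ belong to $Z$, and any element of $Z$ may be appended to $p$. So, by density and the Tarski--Vaught test, $\sigma \prec H$ and $\RR, r, x \in \sigma$. If $D \in \ran(p)$ is dense in $\RR$ then we may append an element of $D \cap Z$ below $r_p$, which proves (1). It follows that for each sequence name $\rho \in \sigma$, $\rho^h$ is a function from $\omega$ to $\sigma$, and that $\rho^h \in [c]$ whenever some element of $h$ forces $\rho \in [c]$.

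Now let $u$ and $\rho$ be as in (2), and let $D \in V$ be dense in $\PP_u$. We do not assume that $D$ belongs to $\sigma$. The filter $G_{g^*}$ contains a condition $(p, Z)$ such that
\begin{equation}\tag{$*$}
u, \rho \in \ran(p) \quad \text{and} \quad r_p \text{ forces that } \rho \text{ is } u\text{-generic.}
\end{equation}
This property passes to stronger conditions. So it suffices to show that any $(p, Z)$ satisfying $(*)$ has an extension which, for some $d \in D$, forces $\rho^h \in [d]$.

Write $Z = \ran(k)$ where $k : \bar H \to H$ is admissible, and let $u = k(\bar u)$. By Lemma \ref{basic}(2), $k(\PP_{\bar u}) = \PP_u$. By Lemma \ref{reduction}(1), $r_p$ has a reduction in $\PP_u$. As $Z \prec H$, it has one of the form $k(\bar c)$ with $\bar c \in \PP_{\bar u}$.

Let $\pi$ be the map which Lemma \ref{shift} associates with $k \res H_{\bar u}$, and take $d \in D$ with $d \leq \pi(\bar c)$. By that lemma, $d = \pi(\bar d)$ for some $\bar d = (q, W) \leq \bar c$. Then $\bar d \in \bar H$, and
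$$k(\bar d) = (k \circ q, k(W)) \leq k(\bar c).$$
Since $k(\bar c)$ is a reduction of $r_p$, some $s \leq r_p$ forces $\rho \in [k(\bar d)]$. All the parameters of this statement are in $Z$, so we may take $s \in Z$.

The condition $(p^\frown s, Z)$ forces that $s \in h$ and $\sigma \subseteq Z$. Hence it forces that $\rho^h$ extends $k \circ q$ and takes its values in
$$k(W) \cap \ran(k) = k[W].$$
That is, it forces $\rho^h \in [\pi(\bar d)] = [d]$.
\end{proof}

\section{Dependent Choice in an Intermediate Model}\label{model}

\subsection{Chains of Generic Sequences}

\begin{defn}
A \emph{chain} of length $n$ is a sequence $t = (u_0, \rho_0, u_1, \dots, \rho_{n-1}, u_n)$ where each $u_i$ is a small pair and $\rho_i$ is a sequence name over $\PP_{u_{i+1}}$ with values in $H_{u_i}$. A \emph{realisation} of $t$ is a sequence $(f_0, \dots, f_n)$ such that each $f_i$ is $u_i$-generic and $f_i = \rho_i^{f_{i+1}}$ for $i < n$.

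The conditions of $\GG$ are those $(t; c)$ such that $t$ is a chain as above and $c \in \PP_{u_n}$ forces that the generic sequence is the last term of a realisation of $t$. A realisation of $(t; c)$ is a realisation of $t$ with $f_n \in [c]$. We set $(t'; c') \leq (t; c)$ if $t$ is an initial segment of $t'$ and $c'$ forces that the resulting realisation of $t'$ begins with a realisation of $(t; c)$.
\end{defn}

\noindent Thus $\GG$ is a set. It is definable without parameters in Setting R and from $Y$ in Setting L. For every small $u$ and $c \in \PP_u$, $(u; c)$ is a condition of length $0$.

Let $G \subseteq \GG$ be $V$-generic. Any chain can be lengthened by repeating its last pair with the canonical name, so $G$ determines an infinite chain $(u_0, \rho_0, u_1, \dots)$. Set $f_n(i) = y$ if there is some $(t; c) \in G$ of length at least $n$ such that $c$ forces term $n$ of the realisation to take the value $y$ at $i$. Let $\dot f_n$ be the corresponding sequence name over $\GG$.

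\begin{lemma}\label{generic chain}
Let $(t; c)$ be a condition such that $t$ is the initial segment of length $n$ of the generic chain. Then $(f_0, \dots, f_n)$ realises $t$, and $(t; c) \in G$ if and only if $f_n \in [c]$.
\end{lemma}

\begin{proof}
Consider a condition whose chain extends $t$, and write $g_i$ for term $i$ of its realisation. By strengthening its last entry we can make that entry do any one of the following:
\begin{itemize}
\item for a given dense $D \subseteq \PP_{u_i}$, force $g_i \in [d]$ for a particular $d \in D$;
\item for given $i < n$ and $m \in \omega$, force $g_{i+1} \in [d]$ and $g_i(m) = y$ for a particular $(d, m, y) \in \rho_i$;
\item either force $g_n \in [c]$ or decide a value of $g_n$ which shows that $g_n \notin [c]$.
\end{itemize}
If the last entry of a condition in $G$ forces $g_i \in [d]$ then $f_i \in [d]$. The lemma therefore follows by genericity.
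\end{proof}

\noindent Realisations are also preserved when we pass to the countable models of the previous section.

\begin{lemma}\label{transfer}
In the situation of Lemma \ref{key}, suppose that $(t; c) \in \GG$ and the sequence names $\tau_0, \dots, \tau_n$ belong to $\sigma$, and that some $s \in h$ forces that $(\tau_0, \dots, \tau_n)$ realises $(t; c)$. Then $(\tau_0^h, \dots, \tau_n^h)$ realises $(t; c)$.
\end{lemma}

\begin{proof}
Write $t = (u_0, \rho_0, \dots, u_n)$. Each $\tau_i^h$ is $u_i$-generic by Lemma \ref{key}(2), and $\tau_n^h \in [c]$. Fix $i < n$ and $m \in \omega$. The conditions which force $\tau_{i+1} \in [d]$ and $\tau_i(m) = y$ for a particular $(d, m, y) \in \rho_i$ form a set in $\sigma$ which is dense below $s$. As $h$ meets this set, $\tau_i^h$ and $\rho_i^{\tau_{i+1}^h}$ agree at $m$.
\end{proof}

\begin{defn}
Let $X$ be the set of all $f \in \bigcup_n V[f_n]$ which are $u$-generic for some small pair $u$. For large $\alpha$ let $T_\alpha$ be the transitive set $V_\alpha \cup X \cup \{V_\alpha, X\}$, where $V_\alpha$ is computed in $V$. Our model is
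$$N = V(X) = \bigcup_\alpha L(T_\alpha).$$
\end{defn}

\noindent Formulae interpreted in $N$ may mention the predicate $V$ and the constant $X$. We shall use the following standard properties of models of this form, for which see \cite{gri}.

First, $N \models \ZF$, and its schemes may also mention any class $P \subseteq V$ for which $V$ satisfies Separation and Replacement. Indeed, $V[G]$ satisfies these schemes for $V$ and $P$, and $N$ is the continuous union of the sets $N_\alpha = \bigcup_{\beta < \alpha} L_\beta(T_\beta)$. The sets $N_\alpha$, $V \cap N_\alpha$ and $P \cap N_\alpha$ all belong to $N$, so Separation follows by reflection in $V[G]$. Replacement and Power Set then hold because any subset of $N$ in $V[G]$ is contained in some $N_\alpha$. In particular, $V[f] \subseteq N$ for each $f \in X$.

Second, every element of $N$ is definable in some $L_\beta(T_\alpha)$ from ordinals and finitely many elements of $T_\alpha$, and each element of $X$ has the form $\rho^{f_n}$ for all large $n$. By coding such definitions in $V$ we obtain a map
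$$F : V \times X \to N,$$
defined in $N$ by a fixed formula, such that each $x \in N$ belongs to $\{ F(v, f_n) : v \in V \}$ for all sufficiently large $n$.

Since $N$ does not depend on how the generic chain begins, a condition can be applied to any of its realisations in $N$, whether or not the condition belongs to $G$.

\begin{lemma}\label{truth}
Suppose that $v \in V$ and that $r \in \GG$ has length $m$ and forces $N \models \varphi(v, \dot f_0, \dots, \dot f_m)$. If $(g_0, \dots, g_m)$ realises $r$ and $g_m \in X$, then $N \models \varphi(v, g_0, \dots, g_m)$.
\end{lemma}

\begin{proof}
Let $r = (t'; c)$. Take $n$ and a sequence name $\rho$ over $\PP_{u_n}$ with $g_m = \rho^{f_n}$, and let $t$ be the initial segment of length $n$ of the generic chain. By the forcing theorem for $\PP_{u_n}$ there is some $d \in G_{f_n}$ such that
$$r_1 = (t; d) \quad \text{and} \quad r_2 = (t'^\frown (\rho, u_n); d)$$
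are conditions and $r_2 \leq r$. By Lemma \ref{generic chain}, $r_1 \in G$.

Replacing the initial segment $t$ by $t'^\frown (\rho, u_n)$ is an isomorphism from the part of $\GG$ below $r_1$ onto the part below $r_2$. It carries $G$ to a generic filter $G'$ which contains $r$ and whose associated sequence is
$$g_0, \dots, g_m, f_n, f_{n+1}, \dots$$
So $G$ and $G'$ give the same $X$, and hence the same $N$.
\end{proof}

\subsection{Finding Branches}

\begin{theorem}\label{DC}
$N \models \DC$.
\end{theorem}

\begin{proof}
Suppose not. Then there are $v, B \in V$, $m \in \omega$ and a condition $r$ of length at least $m$ which forces the following to hold in $N$:
\begin{quote}
$F(v, \dot f_m)$ is a non-empty tree of finite sequences with no maximal node and no infinite branch.
\end{quote}
Here we choose $B$ and $r$ so that $r$ also forces every node of this tree to be $F(b, \dot f_n)$ for some $b \in B$ and $n \in \omega$.

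Let $S$ be the set of tuples $(s, b, n, b', n')$ such that $b, b' \in B$, the condition $s \leq r$ has length at least $\max(n, n')$, and $s$ forces that $F(b, \dot f_n)$ and $F(b', \dot f_{n'})$ are nodes of $F(v, \dot f_m)$ with the second properly extending the first. Apply Lemma \ref{key} to $\GG$, $r$ and $x = (S, B, \langle \dot f_n : n \in \omega \rangle)$ to obtain a small pair $w$.

Now take a new generic filter $G' \subseteq \GG$ whose chain begins with $w$. Let $g$ be its first generic sequence, and let $X'$ and $N'$ be the associated set and model. Let $\sigma, h \in V[g]$ be given by Lemma \ref{key} and put $g_n = \dot f_n^h$. By Lemmas \ref{generic chain} and \ref{transfer}, every element of $h$ is realised by an initial segment of $\langle g_n : n \in \omega \rangle$. In particular, each $g_n$ belongs to $X'$.

The first coordinates of elements of $S$ are dense below $r$. Also, if $(s, b, n, b', n') \in S$ then the conditions $s'$ for which $S$ has an element beginning with $(s', b', n')$ are dense below $s$. Using the genericity of $h$ and an enumeration of $\sigma$, we can therefore construct in $V[g]$ a sequence $\langle (s_i, b_i, n_i) : i \in \omega \rangle$ of elements of $\sigma$ with
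$$s_i \in h \quad \text{and} \quad (s_i, b_i, n_i, b_{i+1}, n_{i+1}) \in S.$$
Apply Lemma \ref{truth} in $N'$ to $r$ and to each $s_i$. We find that, in $N'$, the tree $F(v, g_m)$ has no infinite branch, while the nodes $F(b_i, g_{n_i})$ are strictly increasing in it. But $\langle (b_i, g_{n_i}) : i \in \omega \rangle \in V[g] \subseteq N'$, so this sequence of nodes belongs to $N'$, which is a contradiction.
\end{proof}

\subsection{Homogeneity}

We next prove a converse to Lemma \ref{truth}: what $N$ believes about $f$ is already decided in $V[f]$.

\begin{lemma}\label{homogeneity}
Suppose that $v \in V$, $u$ is small and $f \in X$ is $u$-generic. Then $N \models \varphi(v, f)$ if and only if there is some $c \in G_f$ such that $(u; c)$ forces $N \models \varphi(v, \dot f_0)$.
\end{lemma}

\begin{proof}
By Lemma \ref{truth} it suffices to show that $(u; c)$ decides the statement $N \models \varphi(v, \dot f_0)$ for densely many $c \in \PP_u$. Given $c$, take $r_0 = (t_0; d_0) \leq (u; c)$ which decides it, say positively. Let $\rho$ be a sequence name, over the forcing for the last pair of $t_0$, which $d_0$ forces to be the first term of the realisation. By Lemma \ref{reduction}(1), $d_0$ has a reduction $c_0 \leq c$ with respect to $\rho$. We claim that $(u; c_0)$ forces the statement.

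Otherwise some $r_1 = (t_1; d_1) \leq (u; c_0)$ forces its negation. Forcing below $d_1$ adds a realisation of $r_1$ whose first term lies in $[c_0]$. By Lemma \ref{reduction}(2), a further forcing adds a realisation of $r_0$ with the same first term. Let $\RR$ be this two-step iteration. Fix sequence names over $\RR$ for the terms of the two realisations, using one name for their common first term.

Apply Lemma \ref{key} to $\RR$, with $x$ consisting of these names, $r_0$ and $r_1$. By Lemma \ref{transfer}, we obtain a small pair $w$ such that for any $w$-generic $g$, $V[g]$ contains realisations of $r_0$ and $r_1$ with the same first term $f'$. Let $N'$ be the model given by a generic chain which begins with $w$. By Lemma \ref{truth}, $N'$ satisfies both $\varphi(v, f')$ and its negation, which is a contradiction.
\end{proof}

\begin{cor}\label{subsets of V}
If $b \in N$ and $b \subseteq V$, then $b \in V[f]$ for some $f \in X$.
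\end{cor}

\begin{proof}
Write $b = F(v, f)$ where $f$ is $u$-generic. For $x \in V$, we have $x \in b$ if and only if there is some $c \in G_f$ such that $(u; c)$ forces $x \in F(v, \dot f_0)$. This defines $b$ in $V[f]$.
\end{proof}

\section{Lifting Reinhardt Embeddings}

The construction of $N$ made no reference to a particular embedding. We now show that it preserves all those whose small pieces lie in $V$.

\begin{lemma}\label{lifting}
Work in Setting R or Setting L. Suppose that $j : V \to V$ is elementary, with $j(Y) = Y$ in Setting L, and that $j \res H_u \in V$ for every small pair $u$. Then
$$J(F(v, f)) = F(j(v), j \circ f)$$
defines an elementary embedding $J : N \to N$ which extends $j$.
\end{lemma}

\begin{proof}
Let $f \in X$ be $u$-generic with $u$ small. Then $j(u)$ is small and $j \res H_u$ is an admissible embedding in $V$. So $j \circ f$ belongs to $V[f]$ and is $j(u)$-generic by Lemma \ref{shift}. Thus $j \circ f \in X$. Moreover, if $f \in [c]$ for $c = (p, Z)$ then $j \circ f \in [j(c)]$, because $j(p) = j \circ p$ and $j[Z] \subseteq j(Z)$. It follows that
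\begin{equation}\label{names}
j(\rho)^{j \circ f} = j \circ \rho^f
\end{equation}
for every sequence name $\rho$ over $\PP_u$.

Suppose that $N \models \varphi(v, f)$. By Lemma \ref{homogeneity} there is some $c \in G_f$ such that $(u; c)$ forces $N \models \varphi(v, \dot f_0)$. This is a first order statement about $u$, $c$ and $v$ in $V$, whose only other possible parameter is $Y$. Hence $(j(u); j(c))$ forces $N \models \varphi(j(v), \dot f_0)$. This condition is realised by $j \circ f$, so Lemma \ref{truth} gives $N \models \varphi(j(v), j \circ f)$.

Any $g_1, \dots, g_n \in X$ can be written as $\rho_1^f, \dots, \rho_n^f$ for a single $f \in X$. Using (\ref{names}), and applying the last paragraph to a formula and to its negation, we obtain
$$N \models \varphi(v, g_1, \dots, g_n) \iff N \models \varphi(j(v), j \circ g_1, \dots, j \circ g_n).$$
Since $F$ is a definable surjection, it follows that $J$ is well defined and elementary. Applying the equivalence to the formula $F(v, f) = v'$, for $v' \in V$, shows that $J$ extends $j$.
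\end{proof}

\mainthm

\begin{proof}
By Proposition \ref{reflecting} we are in Setting R, and by Replacement the restriction of $j$ to any set is a set. So $N \models \ZF + \DC$ by Theorem \ref{DC}, and $j$ extends to an elementary $J : N \to N$ by Lemma \ref{lifting}. Finally, $J$ is definable in $N$ from $X$ and the predicates $V$ and $j$, and we have seen that $N$ satisfies Separation and Replacement for these predicates.
\end{proof}

\lowerbound

\begin{proof}
Let $\lambda$ be the supremum of the critical sequence of $j$. In $N$, $\DC$ holds and $J$ restricts to a non-trivial elementary embedding of $V_{\lambda+3}$ into itself. So $N \models \Con(\ZFC + \I_0)$ by Theorem \ref{goldberg}(1). This statement is arithmetic, and so it holds in $V$.
\end{proof}

\noindent The proof of Lemma \ref{lifting} relies on $j$ acting pointwise on sequences of length $\omega$, and the proof of Lemma \ref{key} relies on the stems being finite. This leaves the following open.

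\begin{question}
Is $\ZFR$ equiconsistent with $\ZFR + \DC_{\omega_1}$? Is it equiconsistent with $\ZFR + \DC_\lambda$, where $\lambda$ is the supremum of the critical sequence?
\end{question}

\section[Embeddings of V lambda+2]{Embeddings of $V_{\lambda+2}$}

For $\I_0$ there is one more difficulty. The embedding is not a class of $L(V_{\lambda+1})$, so we must also extend a model in which it is a class, and then check that the two extensions have the same $V_{\lambda+1}$. We use the following model.

\begin{theorem}[Schlutzenberg \cite{sch2}]\label{schlutzenberg}
Assume $\ZF$, suppose that $\I_0$ holds at $\lambda$ and let $Y = V_{\lambda+1}$. Then there is a witness $j : L(Y) \to L(Y)$ such that, for $A = j \res V_{\lambda+2}^{L(Y)}$ and $U = L(Y)[A]$, we have
$$V_{\lambda+2}^U = V_{\lambda+2}^{L(Y)}$$
and $j$ is definable from parameters in $U$. In particular, $U$ contains a non-trivial elementary embedding of its $V_{\lambda+2}$ into itself.
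\end{theorem}

\noindent Fix such $\lambda$, $Y$, $j$ and $U$. Let $K = L(Y)$, and let $\Theta$ be the least non-zero ordinal which is not a surjective image of $Y$ in $K$. We use three standard facts about $K$, for which see \cite[Section 3]{sch2}:
\begin{itemize}
\item $L_\theta(Y)$ is a surjective image of $Y$ for each $\theta < \Theta$.
\item Every set whose transitive closure is a surjective image of $Y$ belongs to $L_\Theta(Y)$.
\item No function from $Y$ to $\Theta$ is cofinal.
\end{itemize}
By Theorem \ref{schlutzenberg} we also have:
\begin{equation}\tag{$\dagger$}
\text{If $S \in K$ is a surjective image of $Y$ in $K$, then every subset of $S$ in $U$ belongs to $K$.}
\end{equation}

Both $K$ and $U$ are in Setting L. They have the same small pairs, since these are coded by subsets of $Y$. By the proof of Lemma \ref{basic} they compute the same forcings $\PP_u$ for small $u$. By $(\dagger)$ and Lemma \ref{basic}(3), they have the same dense subsets of these forcings and the same sequence names over them with values in the base of a small pair. All of these objects lie in $L_\Theta(Y)$. Hence $K$ and $U$ compute the same $\GG$, and a $U$-generic $G \subseteq \GG$ gives the same set $X$ over both. Let
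$$N = K(X) \subseteq N^+ = U(X),$$
with associated surjections $F$ and $F^+$.

Since $j \res V_\lambda \in Y$, we have $j \res Y \in K$. If $u$ is small then $j$ sends the element of $H_u$ defined from $a_u$, $Y$ and $\vec y$ to the element of $j(H_u)$ defined in the same way from $j(a_u)$, $Y$ and $j(\vec y)$. So $j \res H_u \in K$, and Lemma \ref{lifting} applied to $K$ gives an elementary $J : N \to N$ extending $j$.

\begin{lemma}\label{no surjection}
In $N$ there is no surjection from $V_\alpha^N$ onto $\lambda$ for any $\alpha < \lambda$.
\end{lemma}

\begin{proof}
Let $\kappa = \crit(J)$, so that $J$ fixes each element of $V_\kappa^N$. If $\alpha < \kappa$ and $s : V_\alpha^N \to \kappa$ belongs to $N$, then $J(s)$ has the same domain as $s$ and $J(s)(x) = J(s(x)) = s(x)$. So $J(s)$ is not onto $J(\kappa)$, and hence $s$ is not onto $\kappa$. By elementarity the same holds with $j^n(\kappa)$ in place of $\kappa$, and these ordinals are cofinal in $\lambda$.
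\end{proof}

\begin{lemma}\label{same rank}
$V_{\lambda+1}^{N^+} = V_{\lambda+1}^N$.
\end{lemma}

\begin{proof}
Let $B = V_\lambda^N$. By induction on rank, it suffices to show that every $b \subseteq B$ in $N^+$ belongs to $N$. Write $b = F^+(v, g)$ with $v \in U$ and $g \in X$. The plan is to define $b$ from a subset of some $L_\theta(Y)$ with $\theta < \Theta$, and then to apply $(\dagger)$.

Work first in $N$. Composing $F$ with a definable surjection from $\Ord \times Y$ onto $K$, we may write each element of $N$ as $F'(\xi, y, f)$ with $\xi \in \Ord$, $y \in Y$ and $f \in X$. Let
$$B_{y, f} = \{ x \in B : \exists \xi ~ x = F'(\xi, y, f) \},$$
well-ordered first by rank and then by the least such $\xi$. By Lemma \ref{no surjection}, its order type is at most $\lambda$. Let $E(\nu, y, f)$ be its $\nu$th element, when there is one.

For $x \in B$, let $\theta(x)$ be the least $\theta$ for which there are a small pair $w$, a sequence name $\rho$ over $\PP_w$, a $w$-generic $f \in X$ and some $y \in Y$ such that
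$$w, \PP_w, \rho \in L_\theta(Y), \qquad \rho^f = g, \qquad x \in B_{y, f}.$$
Taking $f = f_n$ for large $n$ shows that $\theta(x)$ exists and is below $\Theta$.

We claim that these ordinals are bounded in $\Theta$. For $\alpha < \lambda$, the set $R_\alpha = \{ \theta(x) : x \in V_\alpha^N \}$ has order type less than $\lambda$ by Lemma \ref{no surjection}. So in $N$ there is a partial function from $\lambda \times \lambda$ onto $\bigcup_{\alpha < \lambda} R_\alpha$. By Corollary \ref{subsets of V}, this function belongs to a generic extension of $K$ by $\PP_u$ for some small $u$. By considering the values forced by individual conditions, we see that its range is covered by that of a partial function from $\lambda \times \lambda \times \PP_u$ to $\Theta$ in $K$. As $\lambda \times \lambda \times \PP_u$ is a surjective image of $Y$ in $K$, the claim follows. Fix a limit ordinal $\theta < \Theta$ above every $\theta(x)$.

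Now work in $U$. Let $S$ be the set of $(w, c, \rho, \nu, y) \in L_\theta(Y)$ such that $w$ is a small pair, $c \in \PP_w$, $\rho$ is a sequence name over $\PP_w$, $\nu < \lambda$, $y \in Y$ and
$$(w; c) \text{ forces that } N^+ \models E(\nu, y, \dot f_0) \in F^+\big(v, \rho^{\dot f_0}\big).$$
This makes sense because $N$ and $E$ are definable in $N^+$ from $X$ and $Y$. By $(\dagger)$, $S \in K$. We claim that
$$b = \{ E(\nu, y, f) : (w, c, \rho, \nu, y) \in S, ~ f \in X \text{ is $w$-generic}, ~ f \in [c] \text{ and } \rho^f = g \}.$$
The right-hand side is contained in $b$ by Lemma \ref{homogeneity} applied to $U$. Conversely, if $x \in b$ then take $w$, $\rho$, $f$ and $y$ as in the definition of $\theta(x)$, and take $\nu$ with $x = E(\nu, y, f)$. The same lemma provides the required $c$. This defines $b$ in $N$ from $S$ and $g$, so $b \in N$.
\end{proof}

\izerodc

\begin{proof}
By Theorem \ref{DC} applied to $U$, $N^+ \models \ZF + \DC$. The classes $U$, $K$ and $j$ are definable from parameters in $N^+$, and hence so are $N$ and $J$. By Lemma \ref{same rank}, $N$ and $N^+$ compute the same $L(V_{\lambda+1})$. Since $J(\lambda) = \lambda$, $J$ restricts to an elementary embedding of this model into itself, with the same critical sequence as $j$. So $N^+ \models \I_0$.
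\end{proof}

\equicon

\begin{proof}
The equiconsistency of (1) and (2) is known from \cite{sch2} and \cite[Section 6]{gol}, and (3) contains (2). So suppose that (2) is consistent. By Theorem \ref{I0 with DC} there is a model of $\ZF + \DC + \I_0$. Inside it, form the model $L(Y)[A]$ of Theorem \ref{schlutzenberg}.

This inner model inherits $\DC$ in the usual way. Each of its elements is definable from $Y$, $A$, an ordinal and an element of $Y$. By minimising the ordinals, a branch through any of its trees can be defined from an $\omega$-sequence of elements of $Y$, and any such sequence is coded by an element of $Y$.

So $\ZF + \DC$ is consistent with a non-trivial elementary embedding of $V_{\lambda+2}$ into itself. By Theorem \ref{goldberg}(2), (3) is consistent.
\end{proof}

\noindent Our use of Power Set was to collect the small pairs into a set. Without it we do not know how to obtain the corresponding lower bound for the cofinal embeddings studied in \cite{mat} and \cite{jeo}.

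\begin{question}
Does $\ZF^-_j$ with a non-trivial, cofinal elementary embedding $j : V \to V$ prove the consistency of $\ZFC + \I_1$?
\end{question}

\end{document}
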